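\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Dependence of $K$-theory on $p$]{The $K$-theory of reduced group $L^p$-operator algebras depends on $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

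\begin{abstract}
We construct a finitely generated group $G$ for which the canonical comparison between the $K$-theory of the reduced $L^p$-operator algebra and that of the reduced $C^*$-algebra fails for every $p\neq2$. Whenever $P\subseteq[1,\infty]$ contains $2$ and one other exponent, the map $K_0(F^P_{\red}(G))\to K_0(C^*_{\red}(G))$ has cokernel of infinite rank. The obstruction is an index that assigns to each $K$-theory class a sequence of functions on finite abelian groups. For classes defined over $L^p$, the Fourier multiplier norms of these functions grow polynomially. Using expanders and algebraic geometry codes, we produce projections for which they grow exponentially. Applications concern the $L^p$ assembly map and the Fourier transform of a semidirect product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The reduced $L^p$-operator algebra $F^p_{\red}(G)$ of a discrete group $G$ is the norm closure of $\C G$ acting on $\ell^p(G)$ by convolution. These algebras run from $\ell^1(G)$ at $p=1$ to the reduced $C^*$-algebra $C^*_{\red}(G)$ at $p=2$. To compare different exponents, one takes a nonempty set $P\subseteq[1,\infty]$ and completes $\C G$ in the supremum of the corresponding norms. This gives algebras $F^P_{\red}(G)$ with canonical homomorphisms $F^{P_2}_{\red}(G)\to F^{P_1}_{\red}(G)$ for $P_1\subseteq P_2$; see \cite{BKM}. Chung, Delf\'in and Wang \cite[Proposition 4.13]{CDW} showed that the induced maps on $K$-theory, which make sense for \'etale groupoids, are compatible with groupoid equivalence.

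Many computations have found $K$-theory to be independent of $p$. Phillips \cite{Phi} proved this for the $L^p$ Cuntz algebras. Liao and Yu \cite{LY} proved it for a large class of groups with a Banach version of rapid decay, comparing $F^p_{\red}(G)$ with $C^*_{\red}(G)$ through the involutive algebra $F^{\{p,p'\}}_{\red}(G)$. There are analogous results for groupoids of polynomial growth \cite{AOP}, for Roe algebras \cite{ZZ,WXYZ}, and for crossed products by free and proper actions \cite{CDW}; comparison maps for twisted groupoids are studied in \cite{Can}. The projections of expanders that disprove the coarse Baum--Connes conjecture also exist for all $1<p<\infty$ \cite{CN}.

This leaves the basic question: do the canonical maps induce isomorphisms on $K$-theory for every discrete group? We answer it negatively; see Theorem~\ref{thm:main}.

\begin{mainthm}
There is a finitely generated group $G$ with the following property. For every $p\in[1,\infty]\setminus\{2\}$ and every $P\subseteq[1,\infty]$ containing $p$ and $2$, the canonical map
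\[
K_0\bigl(F^P_{\red}(G)\bigr)\longrightarrow K_0\bigl(C^*_{\red}(G)\bigr)
\]
has cokernel of infinite rank.
\end{mainthm}

The same conclusion holds for $F^{\{p,p'\}}_{\red}(G)$, which equals $F^{\{p,2,p'\}}_{\red}(G)$ by interpolation. We show that the missing classes exist for exponents close to $2$. Thus the $K$-theory changes infinitely often as $p$ approaches $2$. Dependence on $p$ is meant here in terms of the canonical maps; we do not determine the abstract isomorphism types of the $K$-groups.

The Baum--Connes assembly map factors through $K_*(\ell^1(G))$ \cite{Laf}, so it is not surjective for our group. A finitely generated group with this last property was recently constructed by OpenAI \cite{OAI}, where the missing class is detected by its irrational trace. We claim no novelty for the failure of the Baum--Connes conjecture, and we do not use \cite{OAI}. That failure alone does not imply the theorem, since a class outside the image of assembly could exist for all $1<p<\infty$. The main task is to prove that a class has \emph{no} representative over $L^p$, for $p$ arbitrarily close to $2$.

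Our group has the form $A\rtimes\Gamma$. Here $\Gamma$ is a graphical small cancellation group containing a sequence of expanders $X_n$, as in \cite{Gro,Osa}, and $A$ is the dual of a compact group $\Omega$ of configurations on $\Gamma$. A local rule selects a subgraph of the Cayley graph from each configuration, in the manner of Dicks--Schick \cite{DS} and Austin \cite{Aus}. We require configurations to restrict to codewords on every translate of $X_n$. As a result, a translate is either selected entirely or loses most of its vertices. This yields a uniform spectral gap, and hence a projection in $C^*_{\red}(G)$.

To study its class, we compare $X_n$ with its universal cover, following \cite{HLS,WY}. We carry out this comparison inside the whole Cayley graph, for many configurations at once. The result is an index that is a function of the configuration. For a class defined over $L^p$, its norm as an $L^p$ Fourier multiplier is polynomial in $|X_n|$. For our projections, it is the indicator function of an intersection of quadrics, whose multiplier norm is exponential in $|X_n|$. These quadrics are a function field analogue of the integer inner product problem in communication complexity \cite{CLV,CHHS}.

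\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the results we use from small cancellation theory. Section~\ref{sec:geom} derives the geometric facts we need. The group and the projections are constructed in Section~\ref{sec:group}, and the index in Section~\ref{sec:index}. Section~\ref{sec:proof} proves the main theorem, and Section~\ref{sec:app} gives applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p'$ is the conjugate exponent of $p$.

\subsection{Banach algebras associated with semidirect products}

Let $\lambda_p$ be the left regular representation of a discrete group $G$ on $\ell^p(G)$. The algebra $F^P_{\red}(G)$ is the completion of $\C G$ in the norm $\sup_{p\in P}\|\lambda_p(f)\|$. Its elements are determined by their coefficient functions on $G$, so the canonical homomorphisms are injective. By the Riesz--Thorin theorem, the norm is unchanged if $P$ is replaced by the smallest interval containing it.

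Suppose that a countable group $\Gamma$ acts by automorphisms on a compact metrizable abelian group $\Omega$ of exponent $2$. Put $A=\widehat\Omega$ and $G=A\rtimes\Gamma$. Then $\C A$ is the algebra of locally constant functions on $\Omega$, and each $f\in\C G$ is a finite sum $\sum_\gamma f_\gamma\gamma$ with $f_\gamma\in\C A$. For $\omega\in\Omega$, the formula
\[
\pi_\omega(f)(u,v)=f_{u^{-1}v}(u^{-1}\omega)\qquad(u,v\in\Gamma)
\]
defines a representation of $\C G$ by $\Gamma\times\Gamma$ matrices. These are the regular representations of the transformation groupoid $\Gamma\ltimes\Omega$.

Identify $\Gamma\times A$ with $G$ by $(u,a)\mapsto u^{-1}a$. Then $\lambda_p(f)$ is the matrix whose $(u,v)$ entry is convolution on $\ell^p(A)$ by the element $\omega\mapsto\pi_\omega(f)(u,v)$ of $\C A$. In particular,
\begin{equation}\label{eq:Cstar}
\|\lambda_2(f)\|=\sup_{\omega\in\Omega}\|\pi_\omega(f)\|_{B(\ell^2(\Gamma))}.
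\end{equation}

Let $V$ be a finite abelian group of exponent $2$. For $\varphi\in C(V)$ and $\chi\in\widehat V$, write $\widehat\varphi(\chi)=\E_V(\varphi\chi)$, where $\E_V$ is the average over $V$. We let $\varphi$ act on $\ell^p(\widehat V)$ as convolution by $\widehat\varphi$, and denote the norm of this operator by $\|\varphi\|_{M_p}$. Looking at one column and one row of its matrix gives
\begin{equation}\label{eq:Mp}
\|\varphi\|_{M_p}\geq\|\widehat\varphi\|_{\min(p,p')}.
\end{equation}
If $\Lambda=\omega_0+V$ is a coset of a finite subgroup of $\Omega$, with a chosen base point $\omega_0$, we identify $C(\Lambda)$ with $C(V)$. Let $\pi_\Lambda(f)$ be the matrix over $C(\Lambda)$ whose value at $\omega\in\Lambda$ is $\pi_\omega(f)$. It acts on $\ell^p(\Gamma\times\widehat V)$.

\begin{lem}\label{lem:restrict}
For $f\in\C G$ and $1<p<\infty$, we have $\|\pi_\Lambda(f)\|\leq\|\lambda_p(f)\|$.
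\end{lem}

\begin{proof}
Fix a finite set $B\subseteq\Gamma$. Choose a finite subgroup $A_0\leq A$ that maps onto $\widehat V$ and supports the $(u,v)$ entries of $\lambda_p(f)$ for $u,v\in B$. Send $\xi\in\ell^p(\widehat V)$ to the function $a\mapsto a(\omega_0)\,\xi(a|_V)$ on $A_0$, extended by zero to $A$. This map is a multiple of an isometry, and it intertwines the action of $\varphi|_\Lambda$ with convolution by $\varphi$ for every $\varphi\in\C A_0$. Hence the compression of $\pi_\Lambda(f)$ to $B\times\widehat V$ has norm at most $\|\lambda_p(f)\|$. Let $B$ increase to $\Gamma$.
\end{proof}

We also use the Marcinkiewicz--Zygmund theorem \cite{MZ}: if $T$ is bounded on $\ell^p(Y)$ and $\cH$ is a nonzero Hilbert space, then $T\otimes1$ has the same norm on $\ell^p(Y;\cH)$.

\subsection{Graphical small cancellation}

Let $(X_n)$ be a sequence of finite connected bipartite graphs with girths $g_n\geq200$. Let $S$ be a finite set with a fixed-point-free involution $s\mapsto s^{-1}$. A \emph{labelling} assigns a letter of $S$ to each oriented edge, with opposite orientations receiving inverse letters. We call a labelling \emph{admissible} if
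\begin{enumerate}
\item distinct edges leaving a vertex have distinct labels;
\item no simple path of length at least $g_n/100$ in $X_n$ has the same label as another path in $\bigsqcup_jX_j$.
\end{enumerate}

\begin{thm}[Osajda {\cite[Section 2]{Osa}}]\label{thm:osajda}
Suppose that the $X_n$ have uniformly bounded degree, that $\operatorname{diam}X_n=O(g_n)$, and that $\lfloor g_n/100\rfloor$ is strictly increasing. Then there is an admissible labelling by a finite set.
\end{thm}

Fix an admissible labelling. Let $\Gamma$ be the group generated by $S$, with the labels of all closed paths in the $X_n$ as relators. Its Cayley graph has edges from $v$ to $vs$ and path metric $d$. It is bipartite, since all relators have even length. For each $n$, fix a label-preserving map from $X_n$ to the Cayley graph whose image contains $1$. We use the following standard results; see \cite{Oll}, \cite[Lemma 2.13]{Gru} and \cite[Sections 1 and 2]{GrS}.

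\begin{thm}\label{thm:sc}
\leavevmode
\begin{enumerate}
\item Each $X_n$ embeds isometrically. Its image is convex, that is, it contains every geodesic between two of its vertices.
\item Every closed path in the Cayley graph bounds a van Kampen diagram in which the boundary of each face maps to a simple closed path in a translate of some $X_n$, and two faces sharing an edge map to different translates.
\end{enumerate}
\end{thm}

A translate $X=\gamma X_n$ is called a \emph{copy}, and we write $g_X=g_n$. A diagram as in (2) is called \emph{reduced}. By admissibility, a copy determines the pair $(\gamma,n)$. Moreover, a simple path lying in two distinct copies $X$ and $X'$ has length less than $\min(g_X,g_{X'})/100$.

\section{Projections onto copies}\label{sec:geom}

Let $\Delta$ be a diagram that is homeomorphic to a disc and has at least two faces, each bounded by a simple closed path. An \emph{arc} is a maximal path whose interior vertices have degree two. For a face $\Pi$, let $e(\Pi)$ and $i(\Pi)$ count its exterior and interior arcs, and put $\kappa(\Pi)=6-2e(\Pi)-i(\Pi)$. After suppressing vertices of degree two, every vertex has degree at least three. Euler's formula then gives the usual inequality (cf.\ \cite{Str})
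\begin{equation}\label{eq:curv}
\sum_\Pi\kappa(\Pi)\geq6.
\end{equation}

\begin{lem}\label{lem:face}
Suppose that $\partial\Pi$ maps to a closed path in the Cayley graph, and that each interior arc of $\Pi$ has length less than $|\partial\Pi|/100$. Then $\kappa(\Pi)\leq3$. Moreover, $\kappa(\Pi)\leq0$ unless $\Pi$ has exactly one exterior arc and this arc is not a geodesic.
\end{lem}

\begin{proof}
If $e(\Pi)=0$, then $i(\Pi)>100$. If $e(\Pi)\geq2$, then $i(\Pi)\geq2$. If $e(\Pi)=1$, then $i(\Pi)\geq1$. If this single exterior arc is a geodesic, its length is at most $|\partial\Pi|/2$, so $i(\Pi)>50$.
\end{proof}

For each copy $X$, choose a map $\phi_X\colon\Gamma\to X$ sending every vertex to a nearest vertex of $X$. Put $R_X=g_X/25$.

\begin{prop}\label{prop:proj}
Let $X$ be a copy and let $u,v\in\Gamma$.
\begin{enumerate}
\item If some geodesic from $u$ to $v$ has no interior vertex in $X$, then $d(\phi_Xu,\phi_Xv)\leq R_X$.
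\item In all cases, $d(\phi_Xu,\phi_Xv)\leq d(u,v)+2R_X$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $z=\phi_Xu$ and $z'=\phi_Xv$. We may assume that $d(z,z')\geq2$. Passing through $u$ and $v$, we obtain a path from $z$ to $z'$ that consists of at most three geodesics and has no interior vertex in $X$. Let $\delta$ be a shortest path with these properties. It is simple, because removing a loop preserves them.

Consider the reduced diagrams that are homeomorphic to a disc and have boundary $\delta\sigma$, where $\sigma$ is any path in $X$. Such diagrams exist by Theorem~\ref{thm:sc}: if $\sigma$ is a geodesic, then $\delta\sigma$ is a simple closed path. Choose one, $\Delta$, with the least number of faces.

No face $\Pi$ having an edge on $\sigma$ maps to $X$. Indeed, such a face would be disjoint from the interior of $\delta$. The closure of the component of $\Delta\setminus\Pi$ containing the interior of $\delta$ would then be a smaller diagram of the same kind.

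Attach an auxiliary face $\Pi_0$ along $\sigma$, with one new exterior edge. Let $j$ be the number of interior arcs of $\Pi_0$. Each of them lies in $X$ and in another copy. Hence each has length less than $g_X/100$, and Lemma~\ref{lem:face} applies to every face other than $\Pi_0$. The exterior arcs of these faces are subpaths of $\delta$, and at most two of them fail to be geodesics. Thus \eqref{eq:curv} gives $6\leq(4-j)+3+3$. So $j\leq4$, and $d(z,z')\leq|\sigma|\leq R_X$.

(2) If a geodesic from $u$ to $v$ misses $X$, use (1). Otherwise apply (1) to its segments before the first vertex in $X$ and after the last one.
\end{proof}

Let $Z_X$ be the ball in $X$ with centre $\phi_X(1)$ and radius $g_X/8$. Write $X^\circ$ for the set of vertices of $X$ outside $Z_X$.

\begin{prop}\label{prop:decomp}
\leavevmode
\begin{enumerate}
\item If $X'\neq X$ and $d(1,X')\leq d(1,X)$, then $X\cap X'\subseteq Z_X$. In particular, the sets $X^\circ$ are pairwise disjoint.
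\item The edges of the Cayley graph whose endpoints do not lie in a common set $X^\circ$ form a forest.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $v\in X\cap X'$ and $z'=\phi_{X'}(1)$. A geodesic from $1$ to $z'$ has no interior vertex in $X$, so $d(\phi_X1,\phi_Xz')\leq R_X$. Let $y$ be the first vertex of $X$ on a geodesic from $z'$ to $v$. Then $d(\phi_Xz',y)\leq R_X$. By convexity, the segment from $y$ to $v$ lies in both copies, so its length is less than $g_X/100$. Therefore $d(\phi_X1,v)\leq9g_X/100<g_X/8$.

(2) Orient every edge towards $1$, which is possible because the graph is bipartite. It suffices to show that if two edges leave $v$, then their endpoints all lie in one set $X^\circ$.

Extend the two edges to geodesics from $v$ to $1$, and follow these until they first meet again. This gives a simple geodesic bigon, which we fill with a reduced diagram. If the diagram has more than one face, then \eqref{eq:curv} and Lemma~\ref{lem:face} show that two faces have $e=i=1$, and that each contains one corner of the bigon in the interior of its exterior arc. So, whether or not there is more than one face, some face contains both edges, and more than $99/100$ of its boundary lies on the two geodesics, in segments starting at $v$.

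Let $X$ be the copy to which this face maps. One of the two segments has length at least $g_X/3$, so $d(1,v)\geq d(1,X)+g_X/3$. The endpoints of both edges are therefore at distance at least $g_X/3-1>g_X/8$ from $\phi_X(1)$.
\end{proof}

For a function $\xi$ on $\Gamma$ and a copy $X=\gamma X_n$, we regard $\xi|_X$ as the function $v\mapsto\xi(\gamma v)$ on $X_n$.

\begin{cor}\label{cor:extend}
Let $W$ be a finite set. For each $j$, let $Y_j\subseteq W^{X_j}$ be a set that restricts onto $W^Z$ for every ball $Z\subseteq X_j$ of radius $g_j/8$. Then every function $X_n\to W$ extends to a function $\xi\colon\Gamma\to W$ such that $\xi|_X\in Y_j$ for every copy $X=\gamma X_j$ other than $X_n$.
\end{cor}

\begin{proof}
Well-order the copies so that the distance from $1$ is nondecreasing and $X_n$ comes first. Define $\xi$ recursively on one copy at a time. By Proposition~\ref{prop:decomp}(1), the earlier copies meet $X$ inside $Z_X$. Hence the values already assigned on $X$ extend to an element of $Y_j$.
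\end{proof}

\section{The group and its projections}\label{sec:group}

\subsection{Graphs and codes}

Put $D=258$ and $q=2^{14}$. We write $m_n$ for the number of vertices of $X_n$.

\begin{lem}\label{lem:AG}
There are connected bipartite $D$-regular graphs $X_n$ and linear subspaces $L_n\subseteq\F_q^{X_n}$ such that:
\begin{enumerate}
\item $g_n\to\infty$ and $\operatorname{diam}X_n=O(g_n)$;
\item all eigenvalues of $X_n$ other than $\pm D$ have modulus at most $2\sqrt{D-1}$;
\item $L_n$ restricts onto $\F_q^Z$ for every set $Z$ of at most $m_n/16$ vertices;
\item a finite sum of pointwise products of two elements of $L_n$ either vanishes identically or has at most $m_n/4$ zeros.
\end{enumerate}
\end{lem}

\begin{proof}
For each large prime $\ell\equiv1\pmod4$ modulo which $257$ is not a square, Lubotzky, Phillips and Sarnak \cite{LPS} construct a connected bipartite $D$-regular graph with $\ell(\ell^2-1)$ vertices. It satisfies (2), and its girth and diameter are both comparable to $\log\ell$. By the prime number theorem in arithmetic progressions, for every large $N$ one of these graphs has $m$ vertices with $N/2\leq m<N$.

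By \cite{GS}, there are smooth projective curves over $\F_q$ of genus $\mathfrak g\to\infty$ whose number $N$ of rational points satisfies $N/\mathfrak g\to\sqrt q-1=127$. For each such curve of large genus, choose a graph as above. Then $\mathfrak g\leq m/32$. Identify the vertices of the graph with $m$ rational points, and let $o$ be another rational point. Let $L$ consist of the restrictions to the vertices of the rational functions whose only pole is at $o$ and has order at most $b=\lfloor m/8\rfloor$.

If $|Z|\leq m/16$, then $b-|Z|\geq2\mathfrak g-1$, and (3) follows from the Riemann--Roch theorem. A nonzero sum of products has pole order at most $2b$, hence at most $2b\leq m/4$ zeros. This proves (4).
\end{proof}

Since $m_n\geq(D-1)^{g_n/2-1}$, we have $g_n=O(\log m_n)$, and a ball of radius $g_n/8$ in $X_n$ has $O(m_n^{1/3})$ vertices.

Pass to a subsequence to which Theorem~\ref{thm:osajda} applies, and fix an admissible labelling by $S$. Enlarge $S$ by a pair of letters $t^{\pm1}$ that label no edge. We identify $\F_2^S$ with the set of subsets of $S$. For $v\in X_n$, let $w_n(v)\in\F_2^S$ be the set of labels of the edges leaving $v$. It has exactly $D$ elements.

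\begin{lem}\label{lem:random}
For all large $n$ there is a subspace $C_n^0\subseteq(\F_2^S)^{X_n}$ such that, with $C_n=C_n^0+\F_2w_n$:
\begin{enumerate}
\item $C_n^0$ restricts onto $(\F_2^S)^Z$ for every ball $Z$ of radius $g_n/8$;
\item $w_n\notin C_n^0$, and for every $x\in C_n\setminus\{w_n\}$ at most $m_n/4$ vertices $v$ satisfy $|x(v)|=D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_n^0$ be spanned by $j=\lceil m_n^{1/2}\rceil$ independent, uniformly random vectors. For a fixed ball $Z$, (1) fails with probability at most $2^{|S||Z|-j}$. There are at most $m_n$ balls and $|Z|=O(m_n^{1/3})$, so (1) holds with probability tending to one.

A nontrivial combination of the random vectors is uniformly distributed, and so is its sum with $w_n$. A uniformly random subset of $S$ has exactly $D$ elements with probability at most $|S|^{-1/2}\leq1/16$. By Hoeffding's inequality, each of these vectors takes a value of cardinality $D$ at more than $m_n/4$ vertices with probability at most $e^{-m_n/16}$. There are fewer than $2^{j+1}$ such vectors, and the only other elements of $C_n$ are $0$ and $w_n$. Hence (2) also holds with probability tending to one.
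\end{proof}

We discard finitely many graphs, so that Lemma~\ref{lem:random} holds for all $n$ and every ball of radius $g_n/8$ has at most $m_n/16$ vertices. From now on, $\Gamma$ is the group defined by the remaining labelled graphs.

\subsection{The group}

For $y\colon\Gamma\to\F_q$ and $i\in\Z$, write $y_i(v)=y(vt^i)$. Let $\Omega$ be the set of pairs $(x,y)$ of functions $x\colon\Gamma\to\F_2^S$ and $y\colon\Gamma\to\F_q$ such that
\[
x|_X\in C_n\quad\text{and}\quad y_i|_X\in L_n
\qquad\text{for all copies }X=\gamma X_n\text{ and all }i\in\Z.
\]
This is a closed subgroup of $(\F_2^S\times\F_q)^\Gamma$, invariant under left translation. Define
\[
A=\widehat\Omega,\qquad G=A\rtimes\Gamma.
\]
The group $A$ is generated by the translates of the finitely many characters that depend only on the value at $1$. Hence $G$ is finitely generated.

\begin{lem}\label{lem:config}
Fix $n$.
\begin{enumerate}
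\item There is $(x^{(n)},0)\in\Omega$ such that $X_n$ is the only copy $X=\gamma X_j$ with $x^{(n)}|_X=w_j$.
\item Given $\eta_i\in L_n$ for $i\in\Z$, there is $(0,y)\in\Omega$ with $y_i|_{X_n}=\eta_i$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Extend $w_n$ by Corollary~\ref{cor:extend}, with $Y_j=C_j^0$.

(2) Extend each $\eta_i$ to a function $\xi_i$ on $\Gamma$ by Corollary~\ref{cor:extend}, with $Y_j=L_j$. No relator involves $t$. So there is an endomorphism $\rho$ of $\Gamma$ that kills $t$ and fixes the letters other than $t^{\pm1}$, and the exponent sum of $t$ is a homomorphism $\nu\colon\Gamma\to\Z$. On each $X_j$, the map $\rho$ is the identity and $\nu$ vanishes. Put $y(\gamma)=\xi_{\nu(\gamma)}(\rho(\gamma))$. For $v\in X_j$,
\[
y_i(\gamma v)=\xi_{\nu(\gamma)+i}\bigl(\rho(\gamma)v\bigr).
\]
This shows that $(0,y)\in\Omega$ and that $y_i|_{X_n}=\eta_i$.
\end{proof}

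\subsection{A spectral gap}

Fix a finite set $J\subseteq\N$. For $\omega=(x,y)\in\Omega$, put
\[
b_J(v)=\sum_{i\in J}y_{2i}(v)\,y_{2i+1}(v).
\]
Call $v\in\Gamma$ \emph{active} if $|x(v)|=D$ and $b_J(v)=0$. Call the edge from $v$ to $vs$ \emph{retained} if both endpoints are active, $s\in x(v)$, and $s^{-1}\in x(vs)$. The retained edges form a graph of degree at most $D$.

Let $\varphi_s\in\C A$ be the indicator function of the set of $\omega$ for which the edge from $1$ to $s$ is retained. Define
\[
M_J=\frac1D\sum_{s\in S}\varphi_s\,s\in\C G.
\]
Then $D\pi_\omega(M_J)$ is the adjacency matrix of the graph of retained edges. In particular, $M_J$ is self-adjoint.

A copy $X=\gamma X_n$ is \emph{complete} for $(\omega,J)$ if $x|_X=w_n$ and $b_J$ vanishes on $X$. A complete copy is a connected component of the graph of retained edges. Any other copy has at most $m_n/4$ active vertices, by Lemmas~\ref{lem:AG}(4) and~\ref{lem:random}(2).

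\begin{prop}\label{prop:gap}
On the complement of the complete copies, $\pi_\omega(M_J)$ has $\ell^2$-operator norm at most $1/2$. Consequently, the spectrum of $M_J$ in $C^*_{\red}(G)$ is contained in $[-1/2,1/2]\cup\{-1,1\}$.
\end{prop}

\begin{proof}
Let $U$ be the set of active vertices that lie in no complete copy. It contains at most a quarter of the vertices of each copy. We split the retained edges in $U$ according to Proposition~\ref{prop:decomp}. Those in the forest have adjacency matrix of norm at most $2\sqrt{D-1}$, as does any forest of degree at most $D$.

The other edges lie in the disjoint sets $U\cap X^\circ$, and by convexity they belong to the corresponding copies. Their adjacency matrix is block diagonal. Each block is dominated entrywise by $1_UT_X1_U$, where $T_X$ is the adjacency matrix of $X$. Write
\[
T_X=D(E_+-E_-)+T_X',
\]
where $E_\pm$ are the rank one spectral projections for $\pm D$ and $\|T_X'\|\leq2\sqrt{D-1}$. The eigenvectors for $\pm D$ have constant modulus, so $0\leq1_UE_\pm1_U\leq1/4$. Hence $\|1_UT_X1_U\|\leq D/4+2\sqrt{D-1}$.

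The first assertion now follows from $4\sqrt{D-1}+D/4<D/2$. The second follows from the first, Lemma~\ref{lem:AG}(2), and \eqref{eq:Cstar}.
\end{proof}

Let $Q_J\in C^*_{\red}(G)$ be the spectral projection of $M_J$ for the value $1$. Thus
\begin{equation}\label{eq:Q}
Q_J=\lim_{j\to\infty}f_j,\qquad f_j=\tfrac12M_J^{2j}(1+M_J).
\end{equation}

\begin{lem}\label{lem:near2}
There is $p_J<2$ such that $Q_J$ is an idempotent in $F^{[p_J,p_J']}_{\red}(G)$.
\end{lem}

\begin{proof}
Proposition~\ref{prop:gap} gives $\|\lambda_2(f_{j+1}-f_j)\|\leq4^{-j}$. Also $\|f_{j+1}-f_j\|_{\ell^1(G)}\leq c^{j+1}$ for some $c$ depending on $J$. By interpolation, $(f_j)$ converges in $F^{[p_J,p_J']}_{\red}(G)$ if $p_J$ is close enough to $2$. The limit maps to $Q_J$ under an injective homomorphism.
\end{proof}

\section{An index with values in Fourier multipliers}\label{sec:index}

Let $\mathsf F$ be a free group of countably infinite rank. Let $\cN$ be its von Neumann algebra, acting on $\cH=\ell^2(\mathsf F)$, and let $\tau$ be the canonical trace.

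\subsection{Twisting around a copy}

In this subsection, $X=X_n$ is fixed, and we write $\phi=\phi_X$, $R=R_X$ and $g=g_n$. We regard $X$ as a metric graph with edges of length one.

Orient the edges of $X$, and assign distinct free generators of $\mathsf F$ to them. Write the generator assigned to $\varepsilon$ as $\exp(ih_\varepsilon)$, with $h_\varepsilon\in\cN$ self-adjoint and $\|h_\varepsilon\|\leq\pi$. The \emph{holonomy} of a segment of signed length $\theta$ inside $\varepsilon$ is $\exp(i\theta h_\varepsilon)$. The holonomy of a concatenation of segments is the product of their holonomies, from left to right. It depends only on the homotopy class of the path relative to its endpoints. A path of length $\theta$ has holonomy within $\pi\theta$ of $1$.

For vertices $z,z'$ with $d(z,z')<g/2$, let $H(z,z')\in\mathsf F$ be the holonomy of the unique geodesic from $z$ to $z'$. If three vertices have pairwise distances at most $3R$, their geodesic triangle has perimeter less than $g$. Therefore
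\begin{equation}\label{eq:cocycle}
H(z,z')H(z',z'')=H(z,z'').
\end{equation}

The first lemma is a vector-valued form of operator norm localization on trees (cf.\ \cite{WY}).

\begin{lem}\label{lem:twist}
Let $Y$ be a finite set and let $1<p<\infty$. Let $T$ be a bounded operator on $\ell^p(\Gamma\times Y)$, regarded as a $\Gamma\times\Gamma$ matrix, with $T(u,v)=0$ whenever $d(\phi u,\phi v)>3R$. Then the matrix
\[
T^H(u,v)=T(u,v)\otimes H(\phi u,\phi v)
\]
defines an operator on $\ell^p(\Gamma\times Y;\cH)$ of norm at most $3\|T\|$.
\end{lem}

\begin{proof}
Put $r=\lfloor3R\rfloor$, so that $7r<g$. Let $\widetilde X$ be the covering graph of $X$ with vertex set $X\times\mathsf F$, in which $(z,H(z,z')w)$ is adjacent to $(z',w)$ whenever $z$ is adjacent to $z'$. It is a forest. We say that $(u,w)\in\Gamma\times\mathsf F$ is \emph{located} at $(\phi u,w)\in\widetilde X$. The entry of $T^H$ at $((u,w),(v,w'))$ is $T(u,v)$ if the two locations are within distance $r$, and is zero otherwise.

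Choose a root in each component of $\widetilde X$. Let $N_j$ be the set of vertices whose distance from the root lies in $[jr,(j+1)r)$. Then $T^H=T_{-1}+T_0+T_1$, where $T_k$ consists of the entries leading from a location in $N_j$ to one in $N_{j+k}$, for some $j$.

Fix $k$. Consider pairs $\iota=(j,a)$, where $a$ is a vertex at distance $\max(j-1,0)r$ from the root. Let $O_\iota$ and $O'_\iota$ be the sets of descendants of $a$ in $N_j$ and $N_{j+k}$, respectively, counting $a$ as its own descendant. The sets $O_\iota$ are pairwise disjoint, and so are the sets $O_\iota'$. Every nonzero entry of $T_k$ leads from some $O_\iota$ to the corresponding $O'_\iota$.

The set $O_\iota\cup O_\iota'$ has diameter at most $6r$. Since $7r<g$, the covering map is injective on it, and two of its points are within distance $r$ if and only if their images are.

Let $I$ be the set of indices $\iota$. Define
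\[
W\colon\ell^p(\Gamma\times Y;\cH)\longrightarrow\ell^p(\Gamma\times Y;\ell^2(I))
\]
by moving the coordinate $(u,w)$ to $(u,\iota)$ when its location lies in $O_\iota$, and discarding all other coordinates. Define $W'$ in the opposite direction in the same way, using the sets $O_\iota'$. Over each point of $\Gamma\times Y$, these maps are partial isometries of Hilbert spaces, so they are contractive. We have $T_k=W'(T\otimes1)W$. The Marcinkiewicz--Zygmund theorem gives $\|T_k\|\leq\|T\|$.
\end{proof}

The second lemma shows that the twist can be almost removed at distances from $X$ that are large multiples of the girth. This linear scale is the source of the polynomial bound on the index.

\begin{lem}\label{lem:gauge}
There are unitaries $U(u)\in\cN$, for $u\in\Gamma$, such that
\[
\bigl\|U(u)H(\phi u,\phi v)U(v)^*-1\bigr\|\leq\frac{g}{d(u,X)}
\]
whenever $u\notin X$ and $v$ is adjacent to $u$.
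\end{lem}

\begin{proof}
Write $h(u)=d(u,X)$. By Proposition~\ref{prop:proj}(1),
\begin{equation}\label{eq:ball}
d(\phi u,\phi v)\leq R\qquad\text{if }d(u,v)\leq\max(h(u),1).
\end{equation}
Extend $\phi$ over the Cayley graph by sending each edge to a geodesic. Lift it to a map $\widetilde\phi\colon\mathcal T'\to\mathcal T$ from the universal cover of the Cayley graph to the universal cover of $X$. Give the edge $\{u,v\}$ and its lifts the length
\[
\frac{3R}{1+\min(h(u),h(v))},
\]
and let $\varrho$ be the resulting metric on $\mathcal T'$. We claim that, for vertices $a,a'\in\mathcal T'$,
\begin{equation}\label{eq:coarse}
d(\widetilde\phi a,\widetilde\phi a')\leq\varrho(a,a')+R.
\end{equation}
Cut the path from $a$ to $a'$ into consecutive segments, so that a segment starting over $u$ has $\max(h(u),1)$ edges; the last segment may be shorter. Every segment except possibly the last has $\varrho$-length at least $\max(h(u),1)\cdot3R/(1+2h(u))\geq R$. By \eqref{eq:ball}, the image of a segment in $X$ stays in the ball of radius $R$ about $\phi u$, which is a convex subtree. So $\widetilde\phi$ takes the endpoints of each segment to points at distance at most $R$. This proves \eqref{eq:coarse}.

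For a vertex $a\in\mathcal T'$, define a function on the metric tree $\mathcal T$ by
\[
F_a(\zeta)=\sup_{a'}\bigl(d(\zeta,\widetilde\phi a')-\varrho(a,a')\bigr),
\]
where $a'$ ranges over the vertices of $\mathcal T'$. By \eqref{eq:coarse}, it lies between $d(\cdot,\widetilde\phi a)$ and $d(\cdot,\widetilde\phi a)+R$. It is also $1$-Lipschitz, so it has a minimizer $\Psi(a)$. We show that
\begin{equation}\label{eq:cone}
F_a(\zeta)\geq F_a(\Psi(a))+d(\zeta,\Psi(a))\qquad(\zeta\in\mathcal T).
\end{equation}
Let $\zeta'$ lie on the segment from $\Psi(a)$ to $\zeta$, at a small distance $\epsilon>0$ from $\Psi(a)$. Choose one of the functions $F=d(\cdot,\widetilde\phi a')-\varrho(a,a')$ with $F(\zeta')>F_a(\zeta')-\epsilon$. Then
\[
F(\zeta')>F_a(\Psi(a))-\epsilon\geq F(\Psi(a))-\epsilon.
\]
Along any segment in a tree, $F$ first has slope $-1$ and then slope $1$. The last inequality shows that it has slope $1$ from $\zeta'$ to $\zeta$. Thus $F_a(\zeta)\geq F_a(\Psi(a))+d(\zeta,\Psi(a))-2\epsilon$, and \eqref{eq:cone} follows.

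In particular, the minimizer is unique. Since $|F_a-F_{a'}|\leq\varrho(a,a')$, adding the inequalities \eqref{eq:cone} for $(a,\zeta)=(a,\Psi(a'))$ and for $(a',\Psi(a))$ gives
\[
d(\Psi(a),\Psi(a'))\leq\varrho(a,a').
\]
By uniqueness, $\Psi$ has the same equivariance under deck transformations as $\widetilde\phi$. Hence the image in $X$ of the segment from $\Psi(a)$ to $\widetilde\phi(a)$ depends only on the vertex $u\in\Gamma$ below $a$. Let $U(u)$ be its holonomy.

If $a,a'$ are the endpoints of a lift of an edge $\{u,v\}$, then $U(u)H(\phi u,\phi v)U(v)^*$ is the holonomy of the image of the segment from $\Psi(a)$ to $\Psi(a')$. Its distance from $1$ is at most $\pi\varrho(a,a')\leq3\pi R/h(u)\leq g/h(u)$.
\end{proof}

\subsection{Construction of the index}

We now let $n$ vary, writing $\phi_n$, $H_n$ and $U_n$ for the objects just constructed. Fix a sequence $\Lambda=(\Lambda_n)$ of cosets of finite subgroups $V_n\leq\Omega$, with base points. Consider the abelian group
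\[
\mathcal S_\Lambda=\prod_nC(\Lambda_n)\Big/\bigoplus_nC(\Lambda_n)
\]
of all sequences of functions modulo those that are eventually zero.

\begin{thm}\label{thm:index}
For every finite nonempty set $P\subseteq(1,\infty)$ there is a homomorphism
\[
\Ind^P_\Lambda\colon K_0\bigl(F^P_{\red}(G)\bigr)\longrightarrow\mathcal S_\Lambda
\]
with the following properties.
\begin{enumerate}
\item These homomorphisms commute with the canonical maps associated with inclusions $P_1\subseteq P_2$.
\item If $(\psi_n)$ represents an element of the range of $\Ind^P_\Lambda$, then there is $c$ such that $\|\psi_n\|_{M_p}\leq m_n^c$ for all $p\in P$ and all large $n$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the $\Gamma\times\Gamma$ matrices with uniformly bounded entries in $C(\Lambda_n)\otimes\cN$ that are supported within bounded distance of the diagonal. Let $\cB_n$ be their completion in the maximum, over $p\in P$, of the operator norms on $\ell^p(\Gamma\times\widehat V_n;\cH)$. Let $\cB$ be the Banach algebra of bounded sequences in $\prod_n\cB_n$ modulo null sequences.

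\emph{Two homomorphisms.} For $f\in\C G$, put
\[
\alpha_n(f)=\pi_{\Lambda_n}(f)\otimes1,\qquad
\beta_n(f)=U_n\,\pi_{\Lambda_n}(f)^{H_n}\,U_n^*.
\]
Here $U_n$ is the diagonal matrix with entries $U_n(u)$, which is an invertible isometry. By Proposition~\ref{prop:proj}(2), the matrix $\pi_{\Lambda_n}(f)$ satisfies the hypothesis of Lemma~\ref{lem:twist} for all large $n$. For the finitely many other $n$, put $\beta_n(f)=0$. By \eqref{eq:cocycle}, $\beta_n(ff')=\beta_n(f)\beta_n(f')$ for all large $n$. Lemmas~\ref{lem:restrict} and~\ref{lem:twist} now give homomorphisms
\[
\alpha,\beta\colon F^P_{\red}(G)\longrightarrow\cB,\qquad\|\alpha\|\leq1,\quad\|\beta\|\leq3.
\]

\emph{Their difference.} For an integer $k\geq1$, put
\[
B_{n,k}=\{u\in\Gamma:d(u,X_n)\leq kg_n\}.
\]
Let $\cI_k\subseteq\cB$ be the closed subalgebra represented by sequences whose $n$th term is supported in $B_{n,k}\times B_{n,k}$. Let $\cI$ be the closure of $\bigcup_k\cI_k$. Since $g_n\to\infty$, left or right multiplication by $\alpha(f)$ or $\beta(f)$ takes $\cI_k$ into $\cI_{k+1}$ for every $f\in\C G$. So $\cI$ is invariant under multiplication by the ranges of $\alpha$ and $\beta$.

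For $a\in A$, we have $\alpha(a)=\beta(a)$. For $s\in S$, the matrix $\beta_n(s)-\alpha_n(s)$ is a weighted permutation matrix. By Lemma~\ref{lem:gauge}, its rows outside $B_{n,k}$ form a matrix of norm at most $1/k$. Its other rows are supported in $B_{n,k+1}\times B_{n,k+1}$. Hence $\beta(s)-\alpha(s)\in\cI$. By multiplicativity and density, $\alpha-\beta$ takes values in $\cI$.

Thus $(\alpha,\beta)$ is a quasi-homomorphism in the sense of Cuntz \cite{Cun}. Explicitly, the Banach algebra
\[
\mathcal E=\{(f,T)\in F^P_{\red}(G)\oplus\cB:T-\beta(f)\in\cI\}
\]
is an extension of $F^P_{\red}(G)$ by $\cI$, with the two splittings $(\mathrm{id},\alpha)$ and $(\mathrm{id},\beta)$. By split exactness, their difference on $K$-theory is a homomorphism
\begin{equation}\label{eq:quasi}
K_0\bigl(F^P_{\red}(G)\bigr)\longrightarrow K_0(\cI).
\end{equation}

\emph{The trace.} For $T\in\cB_n$ supported in $B_{n,k}\times B_{n,k}$, define
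\[
\tr(T)=\sum_u(\mathrm{id}\otimes\tau)\bigl(T(u,u)\bigr)\in C(\Lambda_n).
\]
This map is a trace. Since $\tau$ is a vector state on $\cH$,
\begin{equation}\label{eq:trace}
\|\tr(T)\|_{M_p}\leq|B_{n,k}|\,\|T\|\qquad(p\in P).
\end{equation}
We extend it to matrices in the usual way.

The algebra $\cI_k$ is unital. By holomorphic functional calculus, an idempotent $E$ in a matrix algebra over $\cI_k$ lifts to a bounded sequence of idempotents $E_n$ supported in $B_{n,k}\times B_{n,k}$. Invertible elements lift to sequences that are eventually invertible, and sufficiently close idempotents are similar. Hence the class of $(\tr E_n)$ in $\mathcal S_\Lambda$ depends only on the similarity class of $E$. We obtain homomorphisms $K_0(\cI_k)\to\mathcal S_\Lambda$ that are compatible as $k$ increases. By continuity of $K_0$, they define a homomorphism on $K_0(\cI)=\varinjlim K_0(\cI_k)$. Let $\Ind^P_\Lambda$ be its composition with \eqref{eq:quasi}.

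The formulas for $\alpha_n$, $\beta_n$ and $\tr$ do not involve $P$, which gives (1). For fixed $k$,
\[
|B_{n,k}|\leq m_n(|S|+1)^{kg_n}=m_n^{O(1)},
\]
because $g_n=O(\log m_n)$. Together with \eqref{eq:trace}, this gives (2).
\end{proof}

\section{Dependence on the exponent}\label{sec:proof}

Fix a finite nonempty set $J\subseteq\N$. Put
\[
V_n=(L_n\times L_n)^J,\qquad
\Sigma_n=\Bigl\{(\eta_{2i},\eta_{2i+1})_{i\in J}\in V_n:\sum_{i\in J}\eta_{2i}\eta_{2i+1}=0\Bigr\}.
\]
For $\eta\in V_n$, set $\eta_j=0$ for all remaining $j\in\Z$. Apply Lemma~\ref{lem:config}(2) to an $\F_2$-basis of $V_n$ and extend linearly. This embeds $V_n$ in $\Omega$ by a homomorphism $\eta\mapsto(0,y^\eta)$ with $y^\eta_j|_{X_n}=\eta_j$ for all $j$. Define
\[
\Lambda_n=(x^{(n)},0)+V_n,
\]
where $x^{(n)}$ comes from Lemma~\ref{lem:config}(1). We identify $\Lambda_n$ with $V_n$, and write $\Lambda(J)=(\Lambda_n)$.

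\begin{prop}\label{prop:compute}
We have $\Ind^{\{2\}}_{\Lambda(J)}[Q_J]=(1_{\Sigma_n})$. If $J'\subseteq\N$ is finite and disjoint from $J$, then $\Ind^{\{2\}}_{\Lambda(J)}[Q_{J'}]$ is the sequence of constant functions $1$.
\end{prop}

\begin{proof}
When $P=\{2\}$, the norm of $\cB_n$ is the maximum over $\omega\in\Lambda_n$ of the norms on $\ell^2(\Gamma;\cH)$. For $\omega\in\Lambda_n$, no copy other than $X_n$ is complete, and $X_n$ is complete for $(\omega,J)$ exactly when $\omega\in\Sigma_n$. Let $e_n$ be the rank one projection onto the constant functions on $X_n$. By Proposition~\ref{prop:gap} and \eqref{eq:Q},
\[
\alpha(Q_J)=(1_{\Sigma_n}\,e_n\otimes1)_n\in\cI_1.
\]

Next we show that $\|\beta_n(M_J)\|\leq1/2$. Fix $\omega\in\Lambda_n$. If $X_n$ is complete, it gives a direct summand of $\pi_\omega(M_J)^{H_n}$. On this summand, the operator is $D^{-1}$ times the adjacency matrix of the forest $\widetilde X$ from Lemma~\ref{lem:twist}. Its norm is at most $2\sqrt{D-1}/D<1/2$. Off the complete copy, or everywhere if there is none, $\pi_\omega(M_J)$ has nonnegative entries and norm at most $1/2$. Multiplying these entries by unitaries cannot increase the norm.

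It follows from \eqref{eq:Q} that $\beta(Q_J)=0$. In $\mathcal E$, the idempotent $(Q_J,\alpha(Q_J))$ is therefore the orthogonal sum of $(Q_J,\beta(Q_J))$ and $(0,\alpha(Q_J))$. So \eqref{eq:quasi} sends $[Q_J]$ to $[\alpha(Q_J)]$, whose trace is $(1_{\Sigma_n})$.

The same argument applies to $J'$, for which $X_n$ is complete at every point of $\Lambda_n$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $1<p<\infty$, and suppose that $|J|\cdot|2/p-1|\geq64$. Then $\|1_{\Sigma_n}\|_{M_p}\geq q^{m_n}$ for all $n$.
\end{lem}

\begin{proof}
Omit the subscript $n$, and write $k=|J|$, $r=\min(p,p')$ and $b=\sum_{i\in J}\eta_{2i}\eta_{2i+1}$. Let $\psi$ be a nontrivial additive character of $\F_q$. Then
\[
\E_V1_\Sigma=q^{-m}\sum_{c\in\F_q^X}\E_V\,\psi\Bigl(\sum_{v\in X}c(v)b(v)\Bigr).
\]
Every summand is nonnegative, since averaging over the variables $\eta_{2i+1}$ gives either $0$ or $1$. The summand for $c=0$ is $1$. Thus $\E_V1_\Sigma\geq q^{-m}$.

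Choose a set $Z$ of $\lfloor m/16\rfloor\geq m/32$ vertices, and put $\theta=\psi(\sum_{v\in Z}b(v))$. By Lemma~\ref{lem:AG}(3), restriction maps $V$ onto $\F_q^{k|Z|}\times\F_q^{k|Z|}$. The function $\theta$ is the pullback of $(\xi,\xi')\mapsto\psi(\xi\cdot\xi')$. Its Fourier transform therefore has modulus $q^{-k|Z|}$ at $q^{2k|Z|}$ points and vanishes elsewhere. Hence
\[
\|\widehat\theta\|_{r'}=q^{-k|Z|(2/r-1)}=q^{-k|Z|\,|2/p-1|}\leq q^{-2m}.
\]
Since $\theta=1$ on $\Sigma$, Parseval's identity and H\"older's inequality give
\[
q^{-m}\leq\E_V(1_\Sigma\theta)\leq\|\widehat{1_\Sigma}\|_r\,\|\widehat\theta\|_{r'}\leq q^{-2m}\|\widehat{1_\Sigma}\|_r.
\]
The result follows from \eqref{eq:Mp}.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be the finitely generated group of Section~\ref{sec:group}. If $P\subseteq[1,\infty]$ contains $2$ and some $p\neq2$, then the canonical map
\[
K_0\bigl(F^P_{\red}(G)\bigr)\longrightarrow K_0\bigl(C^*_{\red}(G)\bigr)
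\]
has cokernel of infinite rank.
\end{thm}

\begin{proof}
By interpolation we may assume that $1<p<\infty$. Since the map factors through $K_0(F^{\{p,2\}}_{\red}(G))$, we may also assume that $P=\{p,2\}$. Choose pairwise disjoint finite sets $J_1,J_2,\ldots\subseteq\N$, each with at least $64/|2/p-1|$ elements. We show that the classes $[Q_{J_j}]$ are linearly independent in the cokernel.

Suppose that a finite integer combination $\sum_jc_j[Q_{J_j}]$ is the image of $\xi\in K_0(F^P_{\red}(G))$, and that $c_i\neq0$. Take $\Lambda=\Lambda(J_i)$. By Theorem~\ref{thm:index}(1) and Proposition~\ref{prop:compute},
\[
\Ind^P_\Lambda(\xi)=\Bigl(c_i1_{\Sigma_n}+\sum_{j\neq i}c_j\Bigr)_n.
\]
By Lemma~\ref{lem:lower}, the $M_p$-norm of the $n$th term is at least $q^{m_n}-\sum_j|c_j|$. This contradicts Theorem~\ref{thm:index}(2).
\end{proof}

\begin{rem}
By \cite[Proposition 4.13]{CDW}, the conclusion also holds for every \'etale groupoid with paracompact unit space that is equivalent to $G$.
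\end{rem}

\section{Applications}\label{sec:app}

Throughout this section, $G=A\rtimes\Gamma$ is the group of Section~\ref{sec:group}.

\subsection{Infinitely many changes of $K$-theory}

Recall that $F^{\{p,p'\}}_{\red}(G)=F^{[p,p']}_{\red}(G)$ for $p\leq2$.

\begin{cor}
There is a sequence $1<p_1<p_2<\cdots$ tending to $2$ such that none of the canonical maps
\[
K_0\bigl(F^{[p_j,p_j']}_{\red}(G)\bigr)\longrightarrow K_0\bigl(F^{[p_{j+1},p_{j+1}']}_{\red}(G)\bigr)
\]
is surjective.
\end{cor}

\begin{proof}
Given $p_j<2$, the proof of Theorem~\ref{thm:main} provides a set $J$ such that $[Q_J]$ does not come from $K_0(F^{[p_j,p_j']}_{\red}(G))$. By Lemma~\ref{lem:near2}, it does come from $K_0(F^{[p_{j+1},p_{j+1}']}_{\red}(G))$ whenever $p_{j+1}$ is close enough to $2$.
\end{proof}

\subsection{The $L^p$ assembly map}

The assembly map with values in $K_*(F^r_{\red}(G))$ is the composition of Lafforgue's assembly map for $\ell^1(G)$ \cite{Laf} with the map induced by $\ell^1(G)\to F^r_{\red}(G)$.

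\begin{cor}
Let $p\in(1,\infty)\setminus\{2\}$. For all $r$ in some neighbourhood of $2$, the map $K_0(F^{\{p,r\}}_{\red}(G))\to K_0(F^r_{\red}(G))$ is not surjective. In particular, the assembly map with values in $K_0(F^r_{\red}(G))$ is not surjective for these $r$.
\end{cor}

\begin{proof}
Choose $J$ as in Lemma~\ref{lem:lower}, and let $r\in[p_J,p_J']$. Then $Q_J$ is an idempotent in $F^{\{r,2\}}_{\red}(G)$. By Theorem~\ref{thm:index}(1) and Proposition~\ref{prop:compute}, its class in $K_0(F^r_{\red}(G))$ has index $(1_{\Sigma_n})$. By Theorem~\ref{thm:index} and Lemma~\ref{lem:lower}, no class from $K_0(F^{\{p,r\}}_{\red}(G))$ has this index. Finally, $\ell^1(G)\to F^r_{\red}(G)$ factors through $F^{\{p,r\}}_{\red}(G)$.
\end{proof}

\subsection{Transformation groupoids}

The algebra $F^P_{\red}(\Gamma\ltimes\Omega)$ is the completion of $\C G$ in the norm
\[
\sup_{p\in P}\,\sup_{\omega\in\Omega}\|\pi_\omega(f)\|_{B(\ell^p(\Gamma))}.
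\]
By Lemma~\ref{lem:restrict} with $V=0$, the Fourier transform on $A$ extends to a contractive homomorphism
\[
\mathcal F_p\colon F^p_{\red}(A\rtimes\Gamma)\longrightarrow F^p_{\red}(\Gamma\ltimes\Omega).
\]
It is an isomorphism for $p=2$. The next result shows that $K$-theory distinguishes every other exponent in $(1,\infty)$ from $2$, by a statement involving that exponent alone.

\begin{cor}
Let $1<p<\infty$. Then $\mathcal F_p$ is surjective on $K_0$ if and only if $p=2$.
\end{cor}

\begin{proof}
Let $p\neq2$, choose $J$ as in Lemma~\ref{lem:lower}, and put $\Lambda=\Lambda(J)$. Each matrix $\pi_\omega(M_J)$ is contractive on $\ell^1(\Gamma)$ and on $\ell^\infty(\Gamma)$. So the differences $f_{j+1}-f_j$ from \eqref{eq:Q} are uniformly bounded on these spaces. By interpolation, $Q_J$ is an idempotent in $F^{\{p,2\}}_{\red}(\Gamma\ltimes\Omega)$. Suppose that its class in $K_0(F^p_{\red}(\Gamma\ltimes\Omega))$ is the image of $\xi\in K_0(F^p_{\red}(G))$. Let $(\psi_n)$ represent $\Ind^{\{p\}}_\Lambda(\xi)$.

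Choose any points $\omega_n\in\Lambda_n$. For the one-point cosets $\{\omega_n\}$, the construction in Theorem~\ref{thm:index} uses only the norms of the operators $\pi_{\omega_n}(f)$. It therefore defines an index on $K_0(F^P_{\red}(\Gamma\ltimes\Omega))$ that is natural in $P$.

Evaluation at $\omega_n$ is contractive on $\cB_n$, because it is restriction to the invariant subspace of functions that are multiples of a fixed character in the variable $\widehat V_n$. It also commutes with $\alpha_n$, $\beta_n$ and $\tr$. Hence the one-point index of the image of $\xi$ is $(\psi_n(\omega_n))$. On the other hand, Proposition~\ref{prop:compute} and naturality in $P$ show that the one-point index of $[Q_J]$ is $(1_{\Sigma_n}(\omega_n))$.

Thus $\psi_n(\omega_n)=1_{\Sigma_n}(\omega_n)$ for all large $n$. Since the sequence $(\omega_n)$ was arbitrary, $\psi_n=1_{\Sigma_n}$ for all large $n$. This contradicts Theorem~\ref{thm:index}(2) and Lemma~\ref{lem:lower}.
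\end{proof}

\begin{thebibliography}{99}

\bibitem{AOP}
A.~Austad, E.~Ortega, and M.~Palmstr{\o}m.
Polynomial growth and property RD$_p$ for \'etale groupoids with applications to $K$-theory.
\emph{J. Noncommut. Geom.}, 19(2):601--645, 2025.

\bibitem{Aus}
T.~Austin.
Rational group ring elements with kernels having irrational dimension.
\emph{Proc. Lond. Math. Soc. (3)}, 107(6):1424--1448, 2013.

\bibitem{BKM}
K.~Bardadyn, B.~Kwa\'sniewski, and A.~McKee.
Banach algebras associated to twisted \'etale groupoids: simplicity and pure infiniteness.
\emph{Trans. Amer. Math. Soc.}, 2026. arXiv:2406.05717.

\bibitem{Can}
Canonical $K$-theory comparisons for twisted $L^p$ groupoid algebras.
Preprint, 2026. arXiv:2612.30796.

\bibitem{CLV}
A.~Chattopadhyay, S.~Lovett, and M.~Vinyals.
Equality alone does not simulate randomness.
In \emph{34th Computational Complexity Conference}, 2019.

\bibitem{CHHS}
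T.-M. Cheung, H.~Hatami, K.~Hosseini, and M.~Shirley.
Separation of the factorization norm and randomized communication complexity.
In \emph{38th Computational Complexity Conference}, 2023.

\bibitem{CDW}
Y.C. Chung, A.~Delf\'in, and Z.~Wang.
Morita equivalence for $L^p$-operator algebras associated with \'etale groupoids.
Preprint, 2026. arXiv:2609.39031.

\bibitem{CN}
Y.C. Chung and P.W. Nowak.
Expanders are counterexamples to the $\ell^p$ coarse Baum--Connes conjecture.
\emph{J. Noncommut. Geom.}, 17(1):305--331, 2023.

\bibitem{Cun}
J.~Cuntz.
A new look at $KK$-theory.
\emph{$K$-Theory}, 1(1):31--51, 1987.

\bibitem{DS}
W.~Dicks and T.~Schick.
The spectral measure of certain elements of the complex group ring of a wreath product.
\emph{Geom. Dedicata}, 93:121--137, 2002.

\bibitem{GS}
A.~Garcia and H.~Stichtenoth.
A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vladut bound.
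\emph{Invent. Math.}, 121(1):211--222, 1995.

\bibitem{Gro}
M.~Gromov.
Random walk in random groups.
\emph{Geom. Funct. Anal.}, 13(1):73--146, 2003.

\bibitem{Gru}
D.~Gruber.
Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations.
\emph{Trans. Amer. Math. Soc.}, 367(3):2051--2078, 2015.

\bibitem{GrS}
D.~Gruber and A.~Sisto.
Infinitely presented graphical small cancellation groups are acylindrically hyperbolic.
\emph{Ann. Inst. Fourier}, 68(6):2501--2552, 2018.

\bibitem{HLS}
N.~Higson, V.~Lafforgue, and G.~Skandalis.
Counterexamples to the Baum--Connes conjecture.
\emph{Geom. Funct. Anal.}, 12(2):330--354, 2002.

\bibitem{Laf}
V.~Lafforgue.
$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes.
\emph{Invent. Math.}, 149(1):1--95, 2002.

\bibitem{LY}
B.~Liao and G.~Yu.
$K$-theory of group Banach algebras and Banach property RD.
Preprint, 2017. arXiv:1708.01982.

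\bibitem{LPS}
A.~Lubotzky, R.~Phillips, and P.~Sarnak.
Ramanujan graphs.
\emph{Combinatorica}, 8(3):261--277, 1988.

\bibitem{MZ}
J.~Marcinkiewicz and A.~Zygmund.
Quelques in\'egalit\'es pour les op\'erations lin\'eaires.
\emph{Fund. Math.}, 32:115--121, 1939.

\bibitem{Oll}
Y.~Ollivier.
On a small cancellation theorem of Gromov.
\emph{Bull. Belg. Math. Soc. Simon Stevin}, 13(1):75--89, 2006.

\bibitem{OAI}
OpenAI.
An irrational-trace counterexample to reduced Baum--Connes.
Preprint, September 2026. \url{https://github.com/openai/math}.

\bibitem{Osa}
D.~Osajda.
Small cancellation labellings of some infinite graphs and applications.
\emph{Acta Math.}, 225(1):159--191, 2020.

\bibitem{Phi}
N.C. Phillips.
Crossed products of $L^p$ operator algebras and the $K$-theory of Cuntz algebras on $L^p$ spaces.
Preprint, 2013. arXiv:1309.6406.

\bibitem{Str}
R.~Strebel.
Small cancellation groups.
Appendix to \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, volume 83 of \emph{Progress in Mathematics}. Birkh\"auser, Boston, 1990.

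\bibitem{WXYZ}
J.~Wang, Z.~Xie, G.~Yu, and B.~Zhu.
$\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces.
Preprint, 2024. arXiv:2411.15070.

\bibitem{WY}
R.~Willett and G.~Yu.
Higher index theory for certain expanders and Gromov monster groups, I.
\emph{Adv. Math.}, 229(3):1380--1416, 2012.

\bibitem{ZZ}
J.~Zhang and D.~Zhou.
$L^p$ coarse Baum--Connes conjecture and $K$-theory for $L^p$ Roe algebras.
\emph{J. Noncommut. Geom.}, 15(4):1285--1322, 2021.

\end{thebibliography}
\end{document}
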